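\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\LIL}{LIL}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbf S}
\newcommand{\F}{\mathcal F}

\begin{document}
\title[Makarov's principle and Brownian motion]{Makarov's principle and Brownian motion\\ with a speed limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ivrii showed that for conformal maps with a $k$-quasiconformal extension, $k<1$, three variance-like characteristics of $\log f'$ have a common universal bound $\Sigma^2(k)$. We strengthen this theorem in two ways, for all $k\le 1$, the case $k=1$ being that of arbitrary conformal maps. First, up to an error $O(t^{1/4+\varepsilon})$ at hyperbolic time $t$, the radial processes $\log f'$ are exactly the complex Brownian motions run at an adapted speed of at most $\Sigma^2(k)$. This identifies all scaling limits and gives the sharp constants in moment and tail estimates. Second, the universal integral means spectrum has an expansion to third order at the origin, whose cubic term is given by the skewness of maps of maximal variance.
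\end{abstract}
\maketitle

\section{Introduction}

Makarov's work on harmonic measure \cite{M85,M90} rests on an analogy: if $f$ is a conformal map of the unit disk, then along a random radius, $\log f'$ behaves like a martingale with bounded increments. In this paper we determine, up to a lower order error, which martingales occur.

Let $m$ be normalized length on the unit circle. We parametrize radii by $r_t=\sqrt{1-e^{-t}}$, so that $t=|\log(1-r_t)|+O(1)$, and write $b_t(\zeta)=b(r_t\zeta)$. The following quantities all play the role of the variance of a Bloch function $b$.
\begin{itemize}
\item The \emph{asymptotic variance}
$$\sigma^2(b)=\limsup_{t\to\infty}\frac1t\int|b_t|^2\,dm .$$
\item The \emph{LIL constant}
$$C_{\LIL}(b)=\esssup_{\zeta}\ \limsup_{t\to\infty}\frac{|b_t(\zeta)|}{\sqrt{t\log\log t}} .$$
\item The curvature at the origin of the \emph{integral means spectrum}
$$\beta_b(\tau)=\limsup_{t\to\infty}\frac1t\log\int|e^{\tau b_t}|\,dm,\qquad\tau\in\C .$$
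\end{itemize}
Let $\bS=\bS_1$ be the class of conformal maps $f:\D\to\C$ with $f(0)=0$, $f'(0)=1$. For $0<k<1$, let $\bS_k$ consist of those which extend $k$-quasiconformally to $\C$. Put
$$\Sigma^2(k)=\sup_{f\in\bS_k}\sigma^2(\log f'),\qquad B_k(\tau)=\sup_{f\in\bS_k}\beta_{\log f'}(\tau).$$

\begin{theorem}[Ivrii \cite{I19}]\label{ivrii}
For $0<k<1$,
$$\lim_{\tau\to0}\frac{B_k(\tau)}{|\tau|^2/4}=\Sigma^2(k)=\sup_{f\in\bS_k}C^2_{\LIL}(\log f').$$
\end{theorem}

Ivrii and Kayumov \cite{IK} proved the analogous statement for the Bloch unit ball. For arbitrary conformal maps, Hedenmalm and Kayumov \cite{HK} estimated the LIL constant through integral means. The size of the constants has recently become clearer. Following OpenAI's disproof of Kraetzer's conjecture \cite{OAI}, Binder, Ivrii, Prause and Smirnov \cite{BIPS} showed that $B_1(\tau)\le\tau^2/4$ for small real $\tau$, and Hedenmalm \cite{H26} showed that $\Sigma^2(1)<1$. We do not use these results. Our concern is with what the constant $\Sigma^2(k)$ governs.

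Let $W$ be a complex Brownian motion in a filtration $(\mathcal G_u)$, normalized by $\E|W(u)|^2=u$. A \emph{clock of speed at most $c$} is a family of stopping times $(A_t)_{t\ge0}$ with
$$A_0=0,\qquad 0\le A_t-A_s\le c\,(t-s)\quad\text{for }s\le t .$$
The processes $X_t=W(A_t)$ are the continuous conformal martingales with $X_0=0$ and $d\langle X,\bar X\rangle\le c\,dt$.

\begin{theorem}\label{main}
Let $0<k\le1$.

{\rm (i)} For every $f\in\bS_k$ one can define, on a common probability space, a uniformly distributed point $\zeta$ of the unit circle, a complex Brownian motion $W$ and a clock $A$ of speed at most $\Sigma^2(k)$, so that for all $\varepsilon>0$ and $t\ge1$,
\begin{equation}\label{eq:main}
\Bigl\|\,\sup_{s\le t}\bigl|\log f'(r_s\zeta)-W(A_s)\bigr|\,\Bigr\|_{L^2}\le C(k,\varepsilon)\,t^{1/4+\varepsilon}.
\end{equation}

{\rm (ii)} Conversely, let $W$ be a complex Brownian motion and $A$ any clock of speed at most $\Sigma^2(k)$. Then there are a map $f\in\bS_k$ and, on an extension of the probability space, a uniformly distributed point $\zeta$ for which \eqref{eq:main} holds.
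\end{theorem}

By the Borel--Cantelli lemma along $t=2^n$, \eqref{eq:main} implies that $\log f'(r_t\zeta)=W(A_t)+O(t^{1/4+\varepsilon})$ almost surely. So any characteristic which is insensitive to such errors takes the same values on $\bS_k$ as on these martingales. The asymptotic variance and the LIL constant are two examples. Here are some more.

\begin{corollary}\label{cor:laws}
Let $0<k\le1$ and $\Sigma^2=\Sigma^2(k)$. For $f\in\bS_k$, consider the random path $X^{f,t}(s)=t^{-1/2}\log f'(r_{st}\zeta)$, $0\le s\le1$.

{\rm (i)} As $t\to\infty$, the set of laws of $X^{f,t}$, $f\in\bS_k$, converges to the set of laws of $(W(A_s))_{s\le1}$, where $A$ has speed at most $\Sigma^2$. The Hausdorff distance between the two sets, in the $L^2$-Wasserstein metric over $C([0,1],\C)$, is $O(t^{-1/4+\varepsilon})$.

{\rm (ii)} If $\Phi:\C\to\mathbb R$ is continuous and of polynomial growth, then
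$$\lim_{t\to\infty}\,\sup_{f\in\bS_k}\int\Phi\Bigl(\frac{\log f'(r_t\zeta)}{\sqrt t}\Bigr)dm=\sup_{T\le\Sigma^2}\E\,\Phi(W(T)),$$
where $T$ ranges over stopping times. In particular, for all $p,x>0$,
\begin{gather*}
\sup_{f\in\bS_k}\int|\log f'(r_t\zeta)|^p\,dm\ \sim\ \Gamma(1+p/2)\,(\Sigma^2t)^{p/2},\\
\sup_{f\in\bS_k}m\bigl\{\log|f'(r_t\zeta)|>x\sqrt t\,\bigr\}\ \to\ \erfc(x/\Sigma).
\end{gather*}

{\rm (iii)} If $f_n\in\bS_k$, $t_n\to\infty$ and $\E|X^{f_n,t_n}(1)|^2\to\Sigma^2$, then $X^{f_n,t_n}$ converges in law to $(W(\Sigma^2s))_{s\le1}$.
\end{corollary}

The tail in (ii) is twice that of the extremal Gaussian. Part (iii) is a functional version, for $\bS_k$, of the central limit theorem proved in \cite{I19} for extremals of the infinitesimal problem.

We now turn to integral means, which are too sensitive to be read off from \eqref{eq:main}. For fixed $k$, Theorem \ref{ivrii} gives $B_k$ up to $o(|\tau|^2)$. In the regime $k\to0$, remainders of order $5/2$ and $8/3-\varepsilon$ were obtained in \cite{I19,I15}. We find the next term. For $b$ with $b(0)=0$, set
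$$V(b,t)=\int|b_t|^2\,dm,\qquad K(b,t)=\int b_t^2\,\overline{b_t}\,dm .$$
Let $\mathcal K_k\subset\C$ be the set of \emph{extremal skewnesses}, that is, of all limits of $K(\log f_n',t_n)/t_n$, where $t_n\to\infty$, $f_n\in\bS_k$ and
$$V(\log f_n',t_n)\ge\Sigma^2(k)\,t_n-\log t_n .$$

\begin{theorem}\label{third}
Let $0<k\le1$. The set $\mathcal K_k$ is non-empty and compact, and as $\tau\to0$ in $\C$,
$$B_k(\tau)=\frac{\Sigma^2(k)}4\,|\tau|^2+\frac{|\tau|^2}8\max_{\kappa\in\mathcal K_k}\re(\kappa\tau)+o(|\tau|^3).$$
\end{theorem}

As a by-product, we can remove the restriction $k<1$ in Theorem \ref{ivrii}, as asked in \cite{I19,I15}.

\begin{corollary}\label{cor:S}
Theorem \ref{ivrii} holds for $0<k\le1$, and one map attains both $\sup\sigma^2$ and $\sup C_{\LIL}^2$. Moreover, $\Sigma^2(1)=\lim_{k\to1^-}\Sigma^2(k)$.
\end{corollary}

\begin{remark}
We do not know whether the exponent $1/4$ in \eqref{eq:main} is optimal. It is the classical exponent of the Skorokhod embedding method \cite{St}. Nor do we compute $\mathcal K_k$. In particular, we do not decide whether it is a single point, or whether the cubic term vanishes.
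\end{remark}

The proofs begin with a version of Ivrii's Box Lemma in which the error is bounded. It comes from a fractal approximation in the tradition of \cite{CJ,AIPP}. The device of composing root transforms with random rotations is taken from the conformal snowflakes of Beliaev and Smirnov \cite{BS}. Brownian motion was applied to Makarov's law by Ba\~nuelos \cite{Ba} and Lyons \cite{Ly}, and invariance principles for dynamical domains were used by Przytycki, Urba\'nski and Zdunik \cite{PUZ}. Corollary \ref{cor:laws}(ii) resembles Peng's nonlinear central limit theorem \cite{Pe}. The main additional ingredients are a concentration estimate for the Brownian clock (Lemma \ref{concentration}), the approximate convexity of $B_k(\tau)/|\tau|^2$ (Lemma \ref{convex}), and a way to switch off an extremal map on prescribed intervals (Lemma \ref{switch}).

\subsection*{Notation}
We fix $k\in(0,1]$ and write $\Sigma^2=\Sigma^2(k)$. Constants may depend on $k$ and on the exponents $p$, $\varepsilon$, and on nothing else unless indicated. We put
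$$\|b\|_{\mathcal B}=\sup_{\D}\,(1-|z|^2)|b'(z)|,\qquad \ell(z)=\log\frac1{1-|z|^2},\qquad\Lambda(b,t,\tau)=\log\int|e^{\tau b_t}|\,dm .$$
Thus $\ell(r_t)=t$. The maps $\phi_a(z)=(z+a)/(1+\bar az)$ satisfy
\begin{equation}\label{eq:ell}
\ell(\phi_a(z))=\ell(a)+\ell(z)+2\log|1+\bar az| .
\end{equation}
We work with the M\"obius invariant family
$$\F_k=\bigl\{\log f'\circ\phi-\log f'(\phi(0)):\ f\in\bS_k,\ \phi\in\operatorname{Aut}\D\bigr\},$$
whose members satisfy $\|b\|_{\mathcal B}\le6$. A point of the upper half-plane $\HH$ is written $z=x+iy$. For standard facts on conformal maps, quasiconformal maps and stochastic calculus, see \cite{Po}, \cite{AIM} and \cite{RY}.

\section{Background in probability}

\subsection{The clock of a Bloch function}
Let $b(0)=0$ and $\|b\|_{\mathcal B}\le N$. Makarov's inequality \cite[Theorem 8.9]{Po} states that
\begin{equation}\label{eq:moments}
\int|b_t|^{2n}\,dm\le n!\,N^{2n}t^n,\qquad n\ge1 .
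\end{equation}
Let $Z$ be a complex Brownian motion started at $0$. In our normalization its generator is $\partial\bar\partial$. Let $T_t$ be the hitting time of $|z|=r_t$ and $\zeta$ the exit point from $\D$. We write $\E_s$ for conditional expectation given the path up to time $T_s$, and put
$$b_t^*=b(Z(T_t)),\qquad Q_t=\int_0^{T_t}|b'(Z(u))|^2\,du .$$
Then $b^*_t$ has the law of $b_t$. The processes $b_t^*$, $(b_t^*)^2$ and $|b_t^*|^2-Q_t$ are martingales, so $\E Q_t=V(b,t)$. By conformal invariance, on an extension of the space there is a complex Brownian motion $W$, in a filtration for which the $Q_t$ are stopping times, such that $b^*_t=W(Q_t)$.

\begin{lemma}\label{clock}
For $0\le s\le t$ and $p\ge1$, with $C=C(N,p)$:

{\rm (i)} $\E_s\exp\{\gamma(1-\gamma)N^{-2}(Q_t-Q_s)\}\le e^{\gamma(t-s)}$ for $0<\gamma<1$;

{\rm (ii)} $\E_s(Q_t-Q_s)^p\le C(1+t-s)^p$ and $\|b_t^*-b_s^*\|_p\le C\sqrt{1+t-s}$;

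{\rm (iii)} $\|b_t^*-b_t(\zeta)\|_p\le C$.
\end{lemma}

\begin{proof}
The function $w=(1-|z|^2)^\gamma$ satisfies
$$\partial\bar\partial w=-\gamma\,\frac{1-\gamma|z|^2}{(1-|z|^2)^2}\,w\le-\gamma(1-\gamma)N^{-2}|b'|^2w .$$
Hence $w(Z)\exp\{\gamma(1-\gamma)N^{-2}\int|b'(Z)|^2du\}$ is a supermartingale, which gives (i). For (ii), take $\gamma=1/(2+2(t-s))$ and apply the Burkholder--Davis--Gundy inequality. Given $Z(T_t)=r_t\xi$, the point $\zeta$ is distributed by the Poisson kernel, so $\PP(|\zeta-\xi|>x(1-r_t))\le C/x$. The hyperbolic distance from $r_t\xi$ to $r_t\zeta$ therefore has uniformly exponential tails, and (iii) follows.
\end{proof}

\subsection{Some useful facts}
Let $\Theta,\Delta\ge0$ be random variables, which may depend on $W$ in any way. For $0<\varepsilon\le1/4$,
\begin{equation}\label{eq:modulus}
\Bigl\|\sup_{u,v\le\Theta,\ |u-v|\le\Delta}|W(u)-W(v)|\Bigr\|_2\le C\,\|1+\Theta\|_2^{\varepsilon}\,\|1+\Delta\|_2^{1/2}.
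\end{equation}
Indeed, $\sup_{u<v}|W(u)-W(v)|(1+v)^{-\varepsilon}(1+v-u)^{-1/2}$ has all moments, by a union bound over intervals with integer endpoints. Now apply H\"older's inequality.

A finite stopping time $Q$, in any filtration for which $W$ is a Brownian motion, can be imitated by a \emph{randomized stopping time} \cite{BC}. Put
$$q(W,U)=\inf\{u:\PP(Q\le u\mid W)\ge U\},$$
with $U$ uniform on $[0,1]$ and independent of $W$. Then $(W,q)$ has the law of $(W,Q)$. Since $\PP(Q\le u\mid W)$ depends only on $W|_{[0,u]}$, the event $\{q\le u\}$ depends only on $U$ and $W|_{[0,u]}$.

Finally, let $b$ be holomorphic on $\HH$ with $y|b'|\le3$. By Makarov \cite{M90} (see also \cite[Section 3]{I19}), the limits $B_I=\lim_{y\to0}|I|^{-1}\int_Ib(x+iy)\,dx$ exist and form a dyadic martingale, and
\begin{equation}\label{eq:martingale}
|B_I-b(x+i|I|)|\le C,\qquad x\in I .
\end{equation}

\section{Building blocks}

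\subsection{Negligible functions}
Call a holomorphic function $\eta$ on $\D$ \emph{negligible} if
$$\eta(0)=0,\qquad\|\eta\|_{\mathcal B}\le C,\qquad\int_{|z|<r_t}|\eta'|^2\,dA\le C(1+t)\quad(t>0).$$
We will meet bounded linear combinations of three examples:
\begin{itemize}
\item $\log h$, where $h$ is univalent and zero-free with $h(0)=1$;
\item $\log(g(z)/z)$, where $g\in\bS$;
\item $\eta$ with $\eta(0)=0$ and $|\eta'|\le C|g'|$, where $g$ is univalent and $|g|\le C$.
\end{itemize}
The Bloch bounds follow from Koebe's theorems. In the first example, the Dirichlet integral is the integral of $|w|^{-2}$ over a subset of an annulus $|\log|w||\le C(1+t)$. In the second, the same argument applies to $g'/g$ on $1/2<|z|<r_t$. The third is clear.

By Parseval's formula, $\frac d{dt}V(\eta,t)=\frac{e^{-t}}{\pi r_t^2}\int_{|z|<r_t}|\eta'|^2dA\le Ce^{-t/2}$. Hence
\begin{equation}\label{eq:negligible}
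\|\eta_t^*-\eta_s^*\|_2\le Ce^{-s/4}\quad(s\le t),\qquad\|\eta_t^*\|_p\le C,
\end{equation}
where the second bound follows by interpolating the first with Lemma \ref{clock}(ii) on unit intervals. Martingale increments over different unit intervals are orthogonal, so $|\E\,b^*_t\overline{\eta_t^*}|\le C\sum_je^{-j/4}$ for $b\in\F_k$. Thus
\begin{equation}\label{eq:Vperturb}
V(b+\eta,t)=V(b,t)+O(1).
\end{equation}

\subsection{Periodic maps}
Let $G$ be conformal on $\HH$, with $G(z+1)=G(z)+1$, and suppose that $G(z)-z$ has a finite limit as $y\to\infty$. Its \emph{disk version} is the map $g\in\bS$ defined by $g(w)=c\,e^{2\pi iG(z)}$, where $w=e^{2\pi iz}$ and $c$ is a normalizing constant. Then
$$\log G'(z)=b^G(w),\qquad\text{where}\quad b^G=\log g'-\log(g(w)/w).$$
The radius $r_t$ corresponds to a height $y_t$, and $y_t\asymp e^{-t}$ for $t\ge1$. Recall that $|G''/G'|\le3/y$.

A \emph{block} is a quasiconformal map $G:\C\to\C$ of dilatation at most $k$ which commutes with $z\mapsto z+1$, is conformal outside the strip $-M\le y\le0$, and satisfies
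$$|\im G(z)-y|\le M\ \text{ on }\C,\qquad G(z)-z\to0\ \text{ as }y\to+\infty .$$
Here $M=M(k)\ge1$ is provided by the next lemma. When $k=1$, any dilatation less than $1$ is allowed. Since $\log(g(w)/w)$ and $b^G$ have bounded Bloch norm, a block satisfies
\begin{equation}\label{eq:growth}
|G(z)-z|+|\log G'(z)|\le C\log(2+1/y),\qquad z\in\HH .
\end{equation}

\begin{lemma}\label{blocks}
Let $b\in\F_k$.

{\rm (i)} There is a negligible $\eta$ such that $b+\eta=\log f'$ for some $f\in\bS_k$.

{\rm (ii)} There are a negligible $\eta$ and blocks $G_\lambda$, $1/2\le\lambda<1$, such that $b^{G_\lambda}\to b+\eta$ locally uniformly as $\lambda\to1$. If $k<1$, then $G_\lambda$ has dilatation at most $\lambda k$, and $|b^{G_\lambda}-b-\eta|\le C(1-\lambda)(1+t)$ on $|w|\le r_t$.
\end{lemma}

\begin{proof}
(i) Let $b$ come from $f_0$ and $\phi$, and let $f_1\in\bS$ be the affine normalization of $f_0\circ\phi$. Then $\log f_1'=b-2\log(1+cz)$ with $|c|<1$. This settles $k=1$. If $k<1$, then $f_1$ extends $k$-quasiconformally to the sphere. Put $w_0=f_1(\infty)$ and $f=f_1/(1-f_1/w_0)\in\bS_k$. Then $\log f'=\log f_1'-2\log(1-f_1/w_0)$, and the last term is negligible.

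(ii) We start from the map $f$ in (i). It suffices to find suitable quasiconformal maps $g_\lambda$ of $\C$, with $g_\lambda|_{\D}\in\bS$, which are conformal outside $1\le|w|\le100$ and satisfy $|g_\lambda(w)|\asymp|w|$ on $\C$. Their lifts under $w=e^{2\pi iz}$ are then blocks.

Suppose $k<1$, and let $\mu$ be the Beltrami coefficient of $f$. For complex $|\lambda|<1/k$, let $g_\lambda$ be the normalized solution with coefficient $\lambda\mu\,1_{\{1<|w|<2\}}$. For $|\lambda|\le1$, we have $|g_\lambda(w)|\asymp|w|$ on $|w|\le3$ by compactness, and on $|w|\ge3$ by the maximum principle. We can write $f=h\circ g_1$, where $h$ is conformal on $g_1(2\D)$. By compactness again, this domain contains a definite neighbourhood of $g_1(\D)$, so $|h''/h'|\le C$ on $g_1(\D)$. Thus $\log h'\circ g_1$ is negligible, and hence so is $\eta=b^{G_1}-b$. On $|w|\le r_t$, the function $b^{G_\lambda}(w)$ is holomorphic in $|\lambda|<1/k$ and bounded by $C(1+t)$. Cauchy's estimate gives the last claim.

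Suppose $k=1$. Choose $w_0\notin f(\D)$ with $|w_0|\le1$ and put $h=\sqrt{1-f/w_0}$. As $|h'(0)|\ge1/2$, the image of $h$ contains the disk of radius $1/8$ about $1$, and so omits the disk of radius $1/8$ about $-1$. Therefore
$$g=\frac2{h'(0)}\cdot\frac{h-1}{h+1}\in\bS,\qquad|g|\le68,\qquad\log g'=\log f'-\log h-2\log\frac{1+h}2 .$$
Hence $\eta=\log g'-\log(g/w)-b$ is negligible. Extend $g_\lambda(w)=g(\lambda w)/\lambda$ from $\overline\D$ to a diffeomorphism of $\C$ which is the identity for $|w|\ge100$. Schwarz's lemma and Koebe's theorem show that $|g_\lambda(w)|\asymp|w|$.
\end{proof}

\subsection{Gluing}
Call a quasiconformal map $\Psi:\C\to\C$ of dilatation at most $k$ \emph{admissible} if it commutes with $z\mapsto z+1$, is conformal on $\HH$, and sends both $\HH$ and the support of its Beltrami coefficient into $\HH$. In a composition of admissible maps, at most one factor fails to be conformal along the orbit of any point. So the composition is admissible, and its dilatation is at most the largest dilatation of a factor.

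\begin{lemma}\label{gluing}
Let $\Psi_1,\Psi_2,\dots$ be admissible, with $|\Psi_j(z)-z|\le\delta_j$ on $\HH$ and $\delta_{j+1}\le\delta_j/2$. Then $F_j=\Psi_1\circ\dots\circ\Psi_j$ converges on $\HH$ to a periodic conformal map $F$ whose disk version $f$ lies in $\bS_k$. If all the dilatations are at most $k'$, then $f\in\bS_{k'}$. Moreover, with $F_0(z)=z$,
\begin{gather*}
|\log F'(z)-\log F_j'(z)|\le C\quad\text{for }y\ge\delta_{j+1},\\
|\log f'(e^{2\pi iz})-\log F'(z)|\le C\delta_1 .
\end{gather*}
\end{lemma}

\begin{proof}
For $n>j$ we have $F_n=F_j\circ R$, where $|R(z)-z|\le2\delta_{j+1}$ on $\HH$. Since $|F_j(z)-z|\le2\delta_1$, the $F_j$ are locally uniformly Lipschitz, and so they converge. For $y\ge8\delta_{j+1}$, Cauchy's estimate gives $|R'(z)-1|\le1/4$, and $R(z)$ is within a bounded hyperbolic distance of $z$. This proves the first inequality for such $y$, and the Bloch property extends it to $y\ge\delta_{j+1}$. The second holds because $\log(f(w)/w)=2\pi i(F(z)-z)+\text{const}$. The claims on $f$ follow from the compactness of $\bS_k$ and $\bS_{k'}$.
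\end{proof}

\begin{lemma}\label{snowflake}
Let $G$ be a block of dilatation at most $k'$, and let $t\ge1$. Then
$$\Sigma^2(k')\ge\frac{V(b^G,t)}{t+C},\qquad B_{k'}(\tau)\ge\frac{\Lambda(b^G,t,\tau)}{t+C}.$$
\end{lemma}

\begin{proof}
Let $N=\lceil5M/y_t\rceil\ge5$, so that $\log N\le t+C$. The maps
$$\Psi_j^0(z)=N^{-j}\bigl(G(N^jz)+3iM\bigr),\qquad\Psi_j^\theta(z)=\Psi_j^0(z+\theta)-\theta\quad(0\le\theta\le1)$$
are admissible, and they move points of $\HH$ by at most $\delta_j=C_GN^{-j}$. Let $\mathcal I(F,y)=\int_0^1|e^{\tau\log F'(x+iy)}|\,dx$, which is non-increasing in $y$, and put $h_j=5MN^{-j-1}$. On the line $y=h_j$ we have $\im\Psi_j^0\le h_j+4MN^{-j}\le h_{j-1}$. Substituting $x-\theta$ for $x$ and integrating in $\theta$ first, we find
\begin{align*}
\int_0^1\mathcal I(F_{j-1}\circ\Psi_j^\theta,h_j)\,d\theta
&=\int_0^1\mathcal I\bigl(F_{j-1},\im\Psi_j^0(x+ih_j)\bigr)\,\bigl|e^{\tau\log(\Psi_j^0)'(x+ih_j)}\bigr|\,dx\\
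&\ge\mathcal I(F_{j-1},h_{j-1})\;\mathcal I(G,5M/N).
\end{align*}
So we can choose $\Psi_j=\Psi_j^{\theta_j}$ inductively to make $\log\mathcal I(F_j,h_j)\ge j\Lambda(b^G,t,\tau)$. Since $h_j/\delta_{j+1}$ does not depend on $j$, Lemma \ref{gluing} gives $f\in\bS_{k'}$ with $\beta_{\log f'}(\tau)\ge\Lambda(b^G,t,\tau)/\log N$.

For the variance, use $\int_0^1|\log F'(x+iy)|^2dx$ in place of $\mathcal I$. The product above becomes a sum. The cross term disappears in the $\theta$-average, because $\log F_{j-1}'$ has mean zero on horizontal lines.
\end{proof}

\section{The Box Lemma with a bounded error}

\begin{lemma}\label{upper}
For every $t>0$,
$$\Sigma^2\le\frac1t\sup_{b\in\F_k}V(b,t),\qquad B_k(\tau)\le\frac1t\sup_{b\in\F_k}\Lambda(b,t,\tau).$$
\end{lemma}

\begin{proof}
Call the two suprema $v$ and $\Lambda$, and let $b=\log f'$ with $f\in\bS_k$. Define $z_0=0$ and $z_{j+1}=\phi_{z_j}(r_t\zeta_j)$, where the $\zeta_j$ are independent and uniform on the circle. The sequence $b(z_j)$ is a martingale, and the invariance of $\F_k$ gives
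$$\E|b(z_n)|^2\le nv,\qquad\E|e^{\tau b(z_n)}|\le e^{n\Lambda}.$$
By \eqref{eq:ell}, $\ell(z_n)-nt$ is a martingale with bounded increments. Thus for $s<t$ we have $\PP(\ell(z_n)\ge ns)\to1$. The law of $z_n$ is rotation invariant and integral means increase with the radius. Hence $V(b,ns)\le(1+o(1))nv$ and $\Lambda(b,ns,\tau)\le n\Lambda+o(1)$. Let $n\to\infty$ and then $s\to t$.
\end{proof}

For $b\in\F_k$, we measure its clock against the speed limit by setting
$$Y_t=Q_t-\Sigma^2t .$$

\begin{lemma}[Box Lemma]\label{box}
We have $\Sigma^2t\le\sup_{\F_k}V(b,t)\le\Sigma^2t+C$ for all $t\ge0$. Moreover, there is a constant $C_0\ge0$ such that
\begin{equation}\label{eq:box}
\E_s(Y_t-Y_s)\le C_0\qquad(b\in\F_k,\ 0\le s\le t).
\end{equation}
\end{lemma}

\begin{proof}
The lower bound is Lemma \ref{upper}. For $t\le1$ the upper bound follows from \eqref{eq:moments}. For $t\ge1$, Lemmas \ref{blocks}(ii) and \ref{snowflake} together with \eqref{eq:Vperturb} give
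\begin{equation}\label{eq:approx}
\frac{V(b,t)-C}{t+C}\le\sup_{k'\le k,\ k'<1}\Sigma^2(k')\le\Sigma^2,
\end{equation}
which proves the upper bound.

Since $|b'|^2\le36\,\partial\bar\partial\ell$, the expected growth of the clock between two stopping times is at most $36$ times that of $\ell(Z)$. This proves \eqref{eq:box} when $t-s\le\log4$. Otherwise put $u=t-s-\log4$ and $a=Z(T_s)$. By \eqref{eq:ell}, the disk $\phi_a(\{|z|<r_u\})$ is contained in $\{|z|<r_t\}$. Let $T'$ be the first exit time from it after $T_s$. The exit point is the image under $\phi_a$ of a uniform point on $|z|=r_u$. So the expected growth of the clock during $[T_s,T']$ is $V(b\circ\phi_a-b(a),u)\le\Sigma^2u+C$. Also $\E_s\ell(Z(T'))=s+u$ by \eqref{eq:ell}, so the expected growth during $[T',T_t]$ is at most $36\log4$.
\end{proof}

Define the \emph{defects}
$$D_{s,t}=C_0+1-\E_s(Y_t-Y_s)\ge1,\qquad D(b,t)=D_{0,t}=C_0+1+\Sigma^2t-V(b,t).$$
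By Lemma \ref{box}, for every $t$ there is $b\in\F_k$ with $D(b,t)\le C_0+2$. The next lemma says that the clock can only fluctuate by losing time on average.

\begin{lemma}\label{concentration}
Let $b\in\F_k$.

{\rm (i)} If $t-s\ge1$, then $\E_s(Y_t-Y_s)^2\le C(t-s)D_{s,t}$.

{\rm (ii)} If $t\ge1$, then $\bigl\|\sup_{s\le u\le t}(Y_u-Y_s)\bigr\|_2\le C\sqrt t\,\log(1+t)$.
\end{lemma}

\begin{proof}
(i) Choose points $s=s_0<\dots<s_n=t$ with gaps in $[1,2]$. Put
$$X_j=Y_{s_j}-Y_{s_{j-1}}\ge-2\Sigma^2,\qquad H_j=C_0-\E_{s_j}(Y_t-Y_{s_j})\ge0 .$$
By \eqref{eq:box},
$$\E_sH_j=C_0-\E_s(Y_t-Y_s)+\E_s(Y_{s_j}-Y_s)\le D_{s,t}+C_0 .$$
Using Lemma \ref{clock}(ii) and $-X_jH_j\le2\Sigma^2H_j$, we get
$$\E_s(Y_t-Y_s)^2=\sum_j\E_s\bigl[X_j^2+2X_j(C_0-H_j)\bigr]\le Cn+4\Sigma^2n\,(D_{s,t}+C_0).$$

(ii) Put $R=\sqrt t$ and $\lambda=c/R$, where $c$ is a small constant. Let $X=Y_{s+R}-Y_s$ and $D=D_{s,s+R}$. The inequality $e^x\le1+x+x^2+e^x1_{\{x>1\}}$ and (i) give
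$$\E_se^{\lambda X}\le1+\lambda(C_0+1-D)+C\lambda^2RD+\E_s\bigl[e^{\lambda X};\,X>R/c\bigr].$$
For small $c$, the terms containing $D$ have a non-positive sum. Lemma \ref{clock}(i) with $\gamma=1/2$ gives $\E_se^{X/144}\le e^{R/2}$, so for small $c$ the last term is at most $e^{-R}\le\lambda/c$. Therefore $\E_se^{\lambda X}\le e^{C\lambda}$.

It follows that for each $i$, the sequence $\exp\{\lambda(Y_{jR}-Y_{iR})-C\lambda(j-i)\}$, $j\ge i$, is a supermartingale. With $n=\lceil R\rceil$, the maximal inequality yields
$$\PP\Bigl(\max_{0\le i\le j\le n}(Y_{jR}-Y_{iR})>x\Bigr)\le Cn\,e^{-\lambda x}.$$
Since $Q$ is increasing, the supremum in (ii) exceeds this maximum by at most $2\Sigma^2R$. Integrating the tail bound completes the proof.
\end{proof}

\section{Applications to integral means}

\begin{lemma}\label{expansion}
Let $b\in\F_k$, $t\ge1$ and $D=D(b,t)$, and let $\eta$ be negligible. Then
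\begin{equation}\label{eq:K}
|K(b,t)|\le Ct\sqrt D,\qquad|K(b+\eta,t)-K(b,t)|\le C\sqrt{tD}.
\end{equation}
If $0<|\tau|\le t^{-5/6}$, then
\begin{equation}\label{eq:Lambda}
\frac{\Lambda(b+\eta,t,\tau)}{|\tau|^2/4}=V(b,t)+\tfrac12\re\bigl(\tau K(b,t)\bigr)+O\bigl(1+t^{-1/6}\sqrt D\,\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $P(w,\bar w)$ be a monomial of degree $d\in\{3,4\}$. By It\^o's formula,
$$\E P(W(Q_t))-\E P(W(\Sigma^2t))=\E\int_{\Sigma^2t}^{Q_t}\partial\bar\partial P(W(u))\,du .$$
By Lemma \ref{concentration}(i), $\|Y_t\|_2\le C\sqrt{tD}$. The maximum of $|W|$ up to time $\max(Q_t,\Sigma^2t)$ has $L^p$ norm $O(\sqrt t)$. So the right side is $O(t^{(d-1)/2}\sqrt D)$. Inserting the Gaussian moments, we obtain the first bound in \eqref{eq:K} and
\begin{equation}\label{eq:fourth}
\int|b_t|^4dm-2V(b,t)^2=O(t^{3/2}\sqrt D),\qquad\int b_t^3\,\overline{b_t}\,dm=O(t^{3/2}\sqrt D).
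\end{equation}
Here we used $D\le Ct$ to replace $\Sigma^2t$ by $V(b,t)$. By \eqref{eq:negligible} and H\"older's inequality, \eqref{eq:fourth} remains true with $b+\eta$ in place of $b$ on the left. For the same reason,
$$K(b+\eta,t)-K(b,t)=2\,\E\bigl[\eta_t^*|b_t^*|^2\bigr]+\E\bigl[\overline{\eta_t^*}\,(b_t^*)^2\bigr]+O(\sqrt t).$$
By \eqref{eq:negligible}, replacing $\eta_t^*$ by $\eta_s^*$ with $s=\min(t,4\log t)$ costs $O(1)$. The martingale properties and $\E\eta_s^*=0$ then give
\begin{align*}
\E\bigl[\overline{\eta_s^*}\,(b_t^*)^2\bigr]&=\E\bigl[\overline{\eta_s^*}\,(b_s^*)^2\bigr]=O(1+s),\\
\E\bigl[\eta_s^*|b_t^*|^2\bigr]&=\E\bigl[\eta_s^*(|b_s^*|^2-Q_s)\bigr]+\E[\eta_s^*Y_t]=O(1+s+\sqrt{tD}).
\end{align*}
This proves the second bound in \eqref{eq:K}.

Now put $g=b+\eta$ and expand $|e^{\tau g}|=e^{\tau g/2}\,\overline{e^{\tau g/2}}$ in powers of $g$ and $\bar g$. Pure positive powers of $g$ or of $\bar g$ have mean zero. By \eqref{eq:moments}, the terms of degree at least five contribute $O(|\tau|^5t^{5/2})$. Taking the logarithm,
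\begin{align*}
\frac{\Lambda(g,t,\tau)}{|\tau|^2/4}={}&V(g,t)+\tfrac12\re\bigl(\tau K(g,t)\bigr)+\frac{|\tau|^2}{16}\Bigl(\int|g_t|^4dm-2V(g,t)^2\Bigr)\\
&+\frac1{12}\re\Bigl(\tau^2\int g_t^3\,\overline{g_t}\,dm\Bigr)+O(|\tau|^3t^{5/2}).
\end{align*}
Formula \eqref{eq:Lambda} follows from \eqref{eq:Vperturb}, \eqref{eq:K} and \eqref{eq:fourth}.
\end{proof}

Put $\psi(\tau)=4B_k(\tau)/|\tau|^2-\Sigma^2$ for $\tau\ne0$, and $\psi(0)=0$. We compare $\psi$ with the \emph{convex} function
$$P_t(\tau)=\frac1t\sup_{b\in\F_k}\Bigl\{V(b,t)+\tfrac12\re\bigl(\tau K(b,t)\bigr)\Bigr\}-\Sigma^2 .$$

\begin{lemma}\label{convex}
If $t\ge1$ and $|\tau|\le t^{-5/6}$, then $|\psi(\tau)-P_t(\tau)|\le C/t$.
\end{lemma}

\begin{proof}
For $\tau=0$ this is Lemma \ref{box}. Otherwise let $U(b)$ be the expression in braces and $U^*$ its supremum. By \eqref{eq:K} and \eqref{eq:Lambda}, both $U(b)$ and $4\Lambda(b,t,\tau)/|\tau|^2$ are equal to
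$$\Sigma^2t-D+O(t^{1/6}\sqrt D),\qquad D=D(b,t).$$
Some $b$ has bounded defect, so $\Sigma^2t-Ct^{1/6}\le U^*\le\Sigma^2t+Ct^{1/3}$. Consequently, if $C_1$ is large and $D\ge C_1t^{1/3}$, both quantities are less than $U^*-1$. If $D\le C_1t^{1/3}$, the error in \eqref{eq:Lambda} is $O(1)$.

Lemma \ref{upper} now gives $4B_k(\tau)/|\tau|^2\le(U^*+C)/t$. Conversely, choose $b$ with $U(b)\ge U^*-1$. Then $D\le C_1t^{1/3}$. Lemmas \ref{blocks}(ii) and \ref{snowflake}, together with \eqref{eq:Lambda}, give $4B_k(\tau)/|\tau|^2\ge(U^*-C)/(t+C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{third}]
For $0<\rho\le1$, apply Lemma \ref{convex} with $t=\rho^{-6/5}$. It shows that on the disk $|\omega|\le1$, the function $\psi(\rho\omega)/\rho$ is within $C\rho^{1/5}$ of a convex function, and it vanishes at $\omega=0$. Hence for $\rho/2\le\rho'\le\rho$,
$$\frac{\psi(\rho'\omega)}{\rho'}\le\frac{\psi(\rho\omega)}{\rho}+C\rho^{1/5}.$$
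Summing a geometric series extends this to all $\rho'\le\rho$. So the limit $h(\omega)=\lim_{\rho\to0}\psi(\rho\omega)/\rho$ exists in $[-\infty,\infty)$. It is a pointwise limit of convex functions with $h(0)=0$. Thus $h(\omega)+h(-\omega)\ge0$, so $h$ is finite, and the convergence is locally uniform in $|\omega|<1$. Clearly $h$ is positively homogeneous. Extending it to $\C$ by homogeneity, we obtain
$$\psi(\tau)=h(\tau)+o(|\tau|).$$

It remains to show that $2h(\omega)=\max_{\mathcal K_k}\re(\kappa\omega)$ for $|\omega|=1$. Suppose that $t\to\infty$, $s\le t^{-5/6}$ and $st\to\infty$. Lemma \ref{convex} with $\tau=s\omega$ gives
\begin{equation}\label{eq:penalty}
\sup_{b\in\F_k}\Bigl\{\frac{\re(\omega K(b,t))}{2t}-\frac{D(b,t)}{st}\Bigr\}=h(\omega)+o(1).
\end{equation}
First take $s=t^{-5/6}$. Along any sequence with $D(b,t)=O(\log t)$, we get $\limsup\re(\omega K(b,t))/t\le2h(\omega)$ for every $\omega$. So $K(b,t)/t$ is bounded along such sequences, and $\re(\kappa\omega)\le2h(\omega)$ on $\mathcal K_k$. The set $\mathcal K_k$ is closed by a diagonal argument, and hence compact.

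Next take $s=(\log t)/t$, and let $b$ attain the supremum in \eqref{eq:penalty} up to $o(1)$. Comparing with \eqref{eq:penalty} for $2s$ shows that $D(b,t)=o(\log t)$. It follows that $\re(\omega K(b,t))/t\to2h(\omega)$. By Lemma \ref{blocks}(i), \eqref{eq:Vperturb} and \eqref{eq:K}, we may replace $b$ by $\log f'$ with $f\in\bS_k$, changing $V$ by $O(1)$ and $K$ by $o(t)$. A subsequence then produces $\kappa\in\mathcal K_k$ with $\re(\kappa\omega)=2h(\omega)$.
\end{proof}

\section{An invariance principle}

\subsection{From maps to clocks}
\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $b=\log f'$, and let $\zeta$, $W$ and $Q$ be as in Section 2. Define
$$A_t=\inf_{s\le t}\bigl\{Q_s+\Sigma^2(t-s)\bigr\}.$$
Since $Q$ is increasing, $0\le A_t-A_s\le\Sigma^2(t-s)$ for $s\le t$. The event $\{A_t<a\}$ is the union of the events $\{Q_s<a-\Sigma^2(t-s)\}$ over rational $s\le t$. So $A_t$ is a stopping time, and $A$ is a clock of speed at most $\Sigma^2$. Moreover,
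$$0\le Q_u-A_u=\sup_{s\le u}(Y_u-Y_s).$$
Lemma \ref{concentration}(ii) and \eqref{eq:modulus}, with $\Theta=Q_t$, therefore give
$$\Bigl\|\sup_{s\le t}|W(Q_{\lfloor s\rfloor})-W(A_s)|\Bigr\|_2\le Ct^{1/4+\varepsilon}.$$
By Lemma \ref{clock}(iii), the maximum of $|b_n(\zeta)-W(Q_n)|$ over integers $n\le t$ has $L^4$ norm at most $Ct^{1/4}$. Finally, $|b_s-b_{\lfloor s\rfloor}|\le C$.
\end{proof}

\subsection{Switching off a block}
For each $L\ge1$, fix $b^{(L)}\in\F_k$ with $D(b^{(L)},L)\le C_0+2$, and let $Q^{(L)}$ be its clock at time $L$. Let $\nu_L$ be the law of $W(Q^{(L)})$, which is also that of $b^{(L)}(r_L\zeta)$. It has mean zero and second moment $O(L)$. By Lemma \ref{concentration}(i),
\begin{equation}\label{eq:QL}
\E Q^{(L)}=\Sigma^2L+O(1),\qquad\operatorname{Var}Q^{(L)}\le CL .
\end{equation}

\begin{lemma}\label{switch}
Let $L\ge L_0(k)$, let $n$ be a positive integer with $\log n\le L^3$, and let $E\subset\mathbb Z$ be $n$-periodic. There is a map $\Psi$ such that $\Psi(nz)/n$ is admissible and the following hold.

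{\rm (i)} On $\HH$, we have $|\Psi(z)-z|\le CL$ and $\im\Psi\ge1$.

{\rm (ii)} If $l\in E$ and $x$ is uniform in $[l,l+1]$, then the law of $\log\Psi'(x+ie^{-L})$ is within $L^2$-Wasserstein distance $C$ of $\nu_L$.

{\rm (iii)} If $l\notin E$, then $\int_l^{l+1}|\log\Psi'(x+ie^{-L})|^2dx\le C\log^2L$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{blocks}(ii) to $b^{(L)}$ and let $G=G_\lambda$. Take $\lambda=1-1/L$ if $k<1$, and $\lambda$ close enough to $1$ if $k=1$. Then $|b^G-b^{(L)}-\eta|\le C$ on $|w|=r_L$. By \eqref{eq:negligible}, the law of $\log G'(x+ie^{-L})$, for $x$ uniform in $[0,1]$, is within Wasserstein distance $C$ of $\nu_L$.

Let $\varphi(x)=\sin^2\pi x$ on the intervals $[l,l+1]$ with $l\notin E$, and $\varphi=0$ elsewhere. Let $h$ be the bounded $n$-periodic holomorphic function on $\HH$ with $\im h=\varphi$ on $\mathbb R$ and $\re h(i\infty)=0$. Both $\varphi$ and $\varphi'$ are bounded and Lipschitz with absolute constants, so their conjugate functions are $O(\log(2+n))$. Hence $|h|+|h'|\le CL^3$. Define
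$$\chi(z)=z+ie^{-L}+L^{-6}\cdot\begin{cases}h(z),&y\ge0,\\ \max(0,1+y)\,h(\bar z),&y<0.\end{cases}$$
The function $\chi(z)-z$ has supremum norm and Lipschitz constant $O(L^{-3})$. So $\chi$ is a quasiconformal homeomorphism of dilatation $O(L^{-3})$. It is conformal outside $-1\le y\le0$, and $\im\chi\ge e^{-L}$ on $\HH$. Set
$$\Psi=G\circ\chi+i(2M+3).$$
If $k<1$, the dilatation of $\Psi$ is at most $k(1-1/L)+CL^{-3}\le k$. The map $\Psi$ is conformal on $\HH$ and on $\{y<-M-1\}$, and it sends $\{y\ge-M-1\}$ into $\{y\ge1\}$. This gives admissibility, and (i) follows from \eqref{eq:growth}. Also $\log\Psi'=\log G'\circ\chi+O(1)$ on $\HH$.

Let $x\in[l,l+1]$. If $l\notin E$, then $\im\chi(x+ie^{-L})\ge L^{-6}\sin^2\pi x$, and \eqref{eq:growth} gives (iii). If $l\in E$, then $u(x)=x+L^{-6}h(x)$ is real, and
$$\chi(x+ie^{-L})=u(x)+2ie^{-L}+O(L^{-3}e^{-L}).$$
Therefore $\log\Psi'(x+ie^{-L})=\log G'(u(x)+ie^{-L})+O(1)$. Since $u'=1+O(L^{-3})$, the law of $u(x)$ modulo $1$ is within $O(L^{-3})$ of the uniform law in total variation. At this height $|\log G'|\le CL$, and (ii) follows.
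\end{proof}

\subsection{From clocks to maps}
We now prove Theorem \ref{main}(ii). The map is built in stages. At each stage we compare the Brownian time used so far with the target clock $A$, and run an extremal block only if we are behind. This decision is random, whereas the map must be deterministic. We therefore record the decision in a few binary digits of the point $x$, where $\zeta=e^{2\pi ix}$.

Fix a large integer $j_0=j_0(k)$. For $j\ge1$, let $L_j=(j+j_0)\log2$, and let $m_j$ be the power of $2$ in $[L_j^2,2L_j^2)$. Put
$$t_0=0,\qquad t_j=t_{j-1}+\log m_j+L_j,\qquad n_j=m_je^{t_{j-1}} .$$
Then $e^{t_j}$ and $n_j$ are powers of $2$, $t_j\asymp j^2$, and $\log n_j\le L_j^3$.

Adjoin independent uniform variables $U_j,U_j',U_j''\in[0,1]$ to the probability space. Let $\mathcal G^j$ be the filtration $\mathcal G$ enlarged at time $0$ by those of index at most $j$. We construct $\mathcal G^j$-stopping times $0=a_0\le a_1\le\dots$, deterministic admissible maps $\Psi_j$, and random dyadic intervals
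$$[0,1]=I_0\supset J_1\supset I_1\supset J_2\supset\cdots,\qquad|J_j|=1/n_j,\quad|I_j|=e^{-t_j}.$$
Each $I_j$ will be uniformly distributed and measurable with respect to $\mathcal H_j=\mathcal G^j_{a_j}$.

\medskip\noindent\emph{Step 1: the decision.}
Let $\epsilon_j=1$ if $A(t_{j-1})>a_{j-1}$, and $\epsilon_j=0$ otherwise. Both times are stopping times, so $\epsilon_j$ is $\mathcal H_{j-1}$-measurable. Let $W^j=W(a_{j-1}+\cdot)-W(a_{j-1})$, and let $q_j=q(W^j,U_j')$ be the randomized stopping time imitating $Q^{(L_j)}$. Put
$$\xi_j=W^j(q_j),\qquad a_j=a_{j-1}+\epsilon_jq_j .$$
By the strong Markov property, $(q_j,\xi_j)$ is independent of $\mathcal H_{j-1}\vee\sigma(U_j,U_j'')$, and $\xi_j$ has law $\nu_{L_j}$. Also $W(a_j)=\sum_{i\le j}\epsilon_i\xi_i$.

\medskip\noindent\emph{Step 2: recording the decision.}
For each dyadic interval $I\subset[0,1]$ of length $e^{-t_{j-1}}$, let $p(I)=\PP(\epsilon_j=1\mid I_{j-1}=I)$. Divide $I$ into $m_j$ equal parts, and call the first $\lfloor p(I)m_j\rfloor$ of them \emph{active}. Let $\Psi$ be given by Lemma \ref{switch}, with $L=L_j$, $n=n_j$, and $E$ the periodic set indexing the active intervals. Put $\Psi_j(z)=\Psi(n_jz)/n_j$.

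With $p=p(I_{j-1})$, let $U=pU_j$ if $\epsilon_j=1$, and $U=p+(1-p)U_j$ otherwise. Then $U$ is uniform on $[0,1]$ and independent of $I_{j-1}$. Let $J_j$ be part number $\lceil m_jU\rceil$ of $I_{j-1}$. Almost surely, $\epsilon_j=1$ whenever $J_j$ is active, and
\begin{equation}\label{eq:mismatch}
\PP(\epsilon_j=1,\ J_j\text{ is not active})\le1/m_j .
\end{equation}

\medskip\noindent\emph{Step 3: the remaining digits.}
Suppose $J_j$ is active. Using the coupling provided by Lemma \ref{switch}(ii), choose $x_j\in J_j$ as a function of $(J_j,\xi_j,U_j'')$ so that, conditionally on $\mathcal H_{j-1}$ and $U_j$, the point $x_j$ is uniform in $J_j$ and $\log\Psi_j'(x_j+ie^{-t_j})-\xi_j$ has second moment at most $C$. If $J_j$ is not active, choose $x_j$ uniformly in $J_j$ using $U_j''$ alone. Let $I_j$ be the dyadic interval of length $e^{-t_j}$ containing $x_j$. It is uniformly distributed. It is $\mathcal H_j$-measurable because $\xi_j$ is used only when $\epsilon_j=1$. By Lemma \ref{switch}(iii) and \eqref{eq:mismatch},
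\begin{equation}\label{eq:stage}
\bigl\|\log\Psi_j'(x_j+ie^{-t_j})-\epsilon_j\xi_j\bigr\|_2\le C\log L_j .
\end{equation}

\medskip\noindent\emph{Step 4: the map.}
For large $j_0$, the map $\Psi_j$ moves points of $\HH$ by at most $CL_j/n_j\le\delta_j:=e^{-t_{j-1}}$. Let $F$ and $f\in\bS_k$ be given by Lemma \ref{gluing}. Since $\im\Psi_j\ge1/n_j$, for every real $x$ the points $\Psi_j(x+ie^{-t_j})$ and $x+ie^{-t_{j-1}}$ are within hyperbolic distance $C\log m_j$ of each other. The chain rule for $F_j=F_{j-1}\circ\Psi_j$ and Lemma \ref{gluing} now give
\begin{equation}\label{eq:increment}
\log F'(x+ie^{-t_j})-\log F'(x+ie^{-t_{j-1}})=\log\Psi_j'(x+ie^{-t_j})+O(\log L_j).
\end{equation}
Let $B$ be the dyadic martingale of $\log F'$. Then $B_{I_0}=0$, and
$$B_{I_j}-W(a_j)=\sum_{i\le j}\bigl(B_{J_i}-B_{I_{i-1}}\bigr)+\sum_{i\le j}\bigl(B_{I_i}-B_{J_i}-\epsilon_i\xi_i\bigr).$$
The first sum is a martingale in the filtration $\sigma(I_j)$, by Step 2, and its increments are $O(\log L_i)$. The second is a martingale in the filtration $\mathcal H_j$, by Step 3 and $\E\xi_i=0$. By \eqref{eq:martingale}, \eqref{eq:increment} and \eqref{eq:stage}, its increments have $L^2$ norm $O(\log L_i)$. Doob's inequality gives
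\begin{equation}\label{eq:error1}
\Bigl\|\max_{i\le j}|B_{I_i}-W(a_i)|\Bigr\|_2\le C\sqrt j\,\log(1+j).
\end{equation}

\medskip\noindent\emph{Step 5: keeping time.}
Let $g_j=a_j-A(t_j)$. If $\epsilon_j=0$, then $g_j\le g_{j-1}$. If $\epsilon_j=1$, then $g_j\le q_j$. Hence $g_j\le\max_{i\le j}\epsilon_iq_i$. For a lower bound, let $i\le j$ be the last index with $\epsilon_i=0$, which exists since $\epsilon_1=0$. Then $g_{i-1}\ge0$, so the speed limit gives
$$g_j\ge-\Sigma^2(t_i-t_{i-1})+\sum_{i<l\le j}\bigl(q_l-\Sigma^2(t_l-t_{l-1})\bigr).$$
By \eqref{eq:QL}, $\E q_l=\Sigma^2(t_l-t_{l-1})+O(\log L_l)$, and the $\mathcal H_j$-martingale $N_j=\sum_{l\le j}\epsilon_l(q_l-\E q_l)$ satisfies $\|N_j\|_2\le Cj$. Our two bounds on $g_j$ therefore yield
$$\max_{i\le j}|g_i|\le Cj\log(1+j)+2\max_{i\le j}|N_i| ,$$
and the right side has $L^2$ norm $O(j\log(1+j))$. For $s\in[t_{i-1},t_i]$ we have $|a_i-A_s|\le|g_i|+Ci$. By \eqref{eq:modulus},
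\begin{equation}\label{eq:error2}
\Bigl\|\max_{i\le j}\ \sup_{t_{i-1}\le s\le t_i}|W(a_i)-W(A_s)|\Bigr\|_2\le Cj^{1/2+\varepsilon}.
\end{equation}

\medskip\noindent\emph{Step 6: conclusion.}
Let $x$ be the common point of the $I_j$. Then $\zeta=e^{2\pi ix}$ is uniformly distributed. Put $b=\log f'$. By Lemma \ref{gluing} and \eqref{eq:martingale}, $b_{t_i}(\zeta)=B_{I_i}+O(1)$. For $t_{i-1}\le s\le t_i$, Lemma \ref{clock}(ii) and (iii) give $\|b_s-b_{t_i}\|_p\le C\sqrt i$. Up to an error $O(1)$, it is enough to consider $O(j^2)$ values of $s\le t_j$. Taking $p$ large, we get
\begin{equation}\label{eq:error3}
\Bigl\|\max_{i\le j}\ \sup_{t_{i-1}\le s\le t_i}|b_s(\zeta)-B_{I_i}|\Bigr\|_2\le Cj^{1/2+\varepsilon}.
\end{equation}
Since $t_j\asymp j^2$, adding \eqref{eq:error1}, \eqref{eq:error2} and \eqref{eq:error3} gives \eqref{eq:main}. \qed

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:laws}]
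Part (i) follows from Theorem \ref{main} by Brownian scaling.

For (ii), note that $A_1$ is a stopping time bounded by $\Sigma^2$, and that every such stopping time $T$ arises from the clock $A_s=\min(\Sigma^2s,T)$. The limit formula follows from (i), with uniform integrability supplied by \eqref{eq:moments}. Since $|w|^p$ is subharmonic, the optimal time for $\Phi(w)=|w|^p$ is $T=\Sigma^2$, and $|W(T)|^2$ is then exponential with mean $\Sigma^2$. By the reflection principle,
$$\sup_{T\le\Sigma^2}\PP\bigl(\re W(T)\ge x\bigr)=\PP\Bigl(\max_{u\le\Sigma^2}\re W(u)\ge x\Bigr)=\erfc(x/\Sigma).$$
This is continuous in $x$, so the tail formula follows by placing the indicator function between continuous functions.

In (iii), the rescaled clocks from Theorem \ref{main}(i) satisfy $\E A_1=\E|W(A_1)|^2\to\Sigma^2$. Since $0\le\Sigma^2s-A_s\le\Sigma^2-A_1$, they converge to $\Sigma^2s$ uniformly in probability.
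\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:S}]
In our normalization, $\limsup|W(u)|/\sqrt{u\log\log u}=1$ almost surely. So Theorem \ref{main}(i) gives $C^2_{\LIL}(\log f')\le\Sigma^2$ on $\bS_k$. Theorem \ref{main}(ii) with $A_t=\Sigma^2t$ gives a map with $C^2_{\LIL}=\sigma^2=\Sigma^2$. The statement about $B_k$ is contained in Theorem \ref{third}. Finally, take $k=1$ in \eqref{eq:approx}, maximize over $b$, and let $t\to\infty$. By Lemma \ref{upper}, this gives $\Sigma^2(1)=\sup_{k'<1}\Sigma^2(k')$.
\end{proof}

\end{document}
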